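\documentclass[11pt]{article}
\usepackage{amsthm,amsmath,amsfonts,amssymb}
\usepackage{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\numberwithin{theorem}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\DD}{{\mathbb D}^{1,2}}
\newcommand{\Acal}{{\mathcal A}}
\newcommand{\Ccal}{{\mathcal C}}
\newcommand{\Ecal}{{\mathcal E}}
\newcommand{\Lcal}{{\mathcal L}}
\newcommand{\Lbar}{\overline{\mathcal L}}
\newcommand{\Scal}{{\mathcal S}}
\newcommand{\Cyl}{{\rm Cyl}}
\newcommand{\II}{{\rm II}}
\newcommand{\Ric}{{\rm Ric}}
\newcommand{\Rm}{{\rm Rm}}
\newcommand{\Id}{{\rm Id}}
\newcommand{\bx}{{\bf x}}
\DeclareMathOperator{\tr}{Tr}

\begin{document}

\title{Essential self-adjointness on Riemannian path and loop spaces}
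\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the Ornstein--Uhlenbeck operator on the path space of a compact Riemannian manifold, and on its loop space, is essentially self-adjoint on smooth cylinder functions. No curvature or symmetry assumption is needed. This settles the Markov uniqueness problem for the diffusions of Driver and R\"ockner, and shows that the weak and strong first-order Sobolev spaces over these spaces coincide. As a consequence we obtain Markov uniqueness for singular weights, including the Bessel-type weights $(\det\Psi)^{\delta-1}$ with $\delta>2$. The proof passes to a larger state space. Dyadic increments and L\'evy areas give global linear coordinates on a space of rough paths. These coordinates lie in the domain of the closure of the operator, and in them the operator has smooth coefficients.
\end{abstract}

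\section{Introduction and preliminaries}

A diffusion constructed from a Dirichlet form is pinned down by its generator only if the generator, restricted to the test functions on which it can be computed, has a single Markovian self-adjoint extension. This property is known as \emph{Markov uniqueness}. Eberle~\cite{Eberle} reduces it to the equality of a weak and a strong Sobolev space. It is the central result of Larsson's paper~\cite{Larsson} on matrix-valued Bessel processes, which live on the set of matrices with nonnegative determinant. The proof there combines capacity estimates, Muckenhoupt weights and mollification, and so depends on the local structure of Euclidean space.

The same question has long been open for the basic curved state spaces of infinite dimension, where these tools are unavailable. In 1992 Driver and R\"ockner~\cite{DR} used Dirichlet forms to construct the Ornstein--Uhlenbeck processes on the path and loop spaces of a compact Riemannian manifold. Uniqueness is classical in the flat case. It is also known for paths and loops in compact Lie groups, with the gradient given by the group structure~\cite{Acosta,Aida95}, and for certain submanifolds of Wiener space~\cite{Aida93}. For a general manifold, Norris~\cite{Norris} constructed a process of Ornstein--Uhlenbeck type from a two-parameter stochastic equation. Elworthy and Li~\cite{EL,ELicm} related Markov uniqueness on path space to the behavior of Sobolev spaces under It\^o maps, and left it open. To our knowledge it has remained so.

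This paper answers the question in a stronger form. On a cylinder function $f(x)=F(x_{s_1},\ldots,x_{s_k})$ the operator in question is
\begin{equation}\label{eq:L}
\Lcal f=\sum_{i,j}G(s_i,s_j)\tr\big(U_{s_i}^\top\,\nabla^2_{ij}F\,U_{s_j}\big)+\sum_i\beta_{s_i}\cdot\nabla_iF .
\end{equation}
Here $G$ is the covariance of Brownian motion or of the Brownian bridge, $U$ is stochastic parallel transport along $x$, and $\beta$ is built from stochastic integrals of the curvature. We show that \emph{$\Lcal$ is essentially self-adjoint, on path space and on loop space, for every compact Riemannian manifold} (Theorem~\ref{T:main}). Markov uniqueness follows. So do the equality of the weak and strong Sobolev spaces, and uniqueness for the martingale problem among processes with square integrable densities (Corollaries~\ref{C:MU}--\ref{C:MP}). We also obtain Markov uniqueness for an infinite-dimensional counterpart of the matrix Bessel generator with parameter $\delta>2$ (Corollary~\ref{C:Bessel}).

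The difficulty is that $U$ and $\beta$ are only measurable functions of the path. They are defined almost everywhere and depend on infinitely many of its values, so the usual regularity estimates for finite-dimensional approximations have nothing to start from.

Our strategy is suggested by~\cite{Larsson}, where the Wishart process is written as the image of a process with a simpler generator on a larger state space. Here the larger space consists of rough paths, and two facts make it useful. First, it has global coordinates in a sequence space $\ell^p$, in which the coefficients of $\Lcal$ are smooth, with no loss of regularity (Theorem~\ref{T:smooth}). Second, smooth functions of these coordinates can be approximated by cylinder functions in the graph norm of $\Lcal$ (Theorem~\ref{T:domain}). The enlargement therefore does not change the closure of the operator.

Several ingredients come from elsewhere. Flows on spaces of rough paths go back to Lyons and Qian~\cite{LQ}, and rough paths were used in analysis on loop spaces by Aida~\cite{Aida11}. The dyadic parametrization of areas underlies the extension theorem of Lyons and Victoir~\cite{LV}; see also~\cite{GIP}. Proving essential self-adjointness through derivative bounds for approximating equations is a classical method; see~\cite{AKR}. The truncation argument for singular weights follows R\"ockner and Zhang~\cite{RZ} and Stannat~\cite{Stannat}.

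We use the following notation and conventions.

\begin{itemize}
\item $M$ is a compact connected Riemannian manifold without boundary, of dimension $n$, isometrically embedded in $\R^N$ with second fundamental form $\II$. We fix points $o,o'\in M$ and an orthonormal frame at $o$, and place $o$ at the origin.

\item Two cases are treated at once. In the \emph{path case} ($\kappa=0$), $\Omega$ is the space of continuous $x:[0,1]\to M$ with $x_0=o$, and $\mu$ is the law of Brownian motion. In the \emph{pinned case} ($\kappa=1$) we also require $x_1=o'$, and $\mu$ is the law of the Brownian bridge. Loop space is the case $o'=o$. We write $\E$ for expectation under $\mu$, $\|\cdot\|_q$ for the norm of $L^q(\mu)$, and $(\cdot,\cdot)$ for the inner product of $L^2(\mu)$.

\item $H$ is the space of absolutely continuous $h:[0,1]\to\R^n$ with $h_0=0$, $\kappa h_1=0$ and $|h|^2=\int_0^1|\dot h_r|^2dr<\infty$. Its inner product is $\langle\cdot,\cdot\rangle$ and its reproducing kernel is $G(s,r)=\min(s,r)-\kappa sr$. We identify $H$ with its dual.

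\item $I=[s,t]$ denotes a dyadic subinterval of $[0,1]$, with left and right halves $I_-$ and $I_+$. We set $\Delta_Iv=v_t-v_s$. For $v,w\in\R^N$ we set $v\wedge w=vw^\top-wv^\top$.

\item We fix $\alpha=2/5$ and $p=12$. What matters is that $p$ is even and
\begin{equation}\label{eq:exp}
\alpha>1/3,\qquad 2\alpha+1/p<1,\qquad p(1/2-\alpha)>1 .
\end{equation}
The last inequality says that $(|I|^\gamma)_I\in\ell^p$ for all $\gamma\ge1/2-\alpha$.

\item $\|\cdot\|$ is the norm of $\ell^p$, of $\ell^p(H)$, or of a multilinear form on $\ell^p$. The projection onto the first $j$ coordinates is $P_j$. Let $\gamma$ be an isonormal Gaussian process on $H$. For $\sigma,\tau\in\ell^p(H)$ and a bounded bilinear form $Q$ on $\ell^p$, let $\tr Q(\sigma,\tau)$ be the expectation of $Q((\gamma(\sigma_i))_i,(\gamma(\tau_i))_i)$. It equals $\sum Q_{ij}\langle\sigma_i,\tau_j\rangle$ if $Q$ involves finitely many coordinates. The $p$th moment of $\|(\gamma(\sigma_i))_i\|$ is a constant multiple of $\|\sigma\|^p$, so
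\begin{equation}\label{eq:tr}
|\tr Q(\sigma,\tau)|\le C\|Q\|\,\|\sigma\|\,\|\tau\| .
\end{equation}

\item A map between Banach spaces is \emph{regular} if it is infinitely Fr\'echet differentiable, and it and each of its derivatives are bounded on bounded sets. A bounded multilinear expression in regular maps is regular. $C^2_b(\ell^p)$ consists of the $C^2$ functions $F$ with $F$, $F'$ and $F''$ bounded.
\end{itemize}

Section~\ref{S:def} recalls the construction of the operator, and Section~\ref{S:large} introduces the larger state space. The uniqueness results are in Section~\ref{S:uniq}. They rest on Theorems~\ref{T:smooth} and~\ref{T:domain}, which are proved in Sections~\ref{S:smooth} and~\ref{S:domain}. Section~\ref{S:Bessel} treats singular weights, and Appendix~\ref{A:gal} contains an approximation result in $\ell^p$.

\section{Definition and existence}\label{S:def}

Let $x$ be the coordinate process on $\Omega$. Let $U_s:\R^n\to T_{x_s}M\subset\R^N$ be stochastic parallel transport of the fixed frame, with columns $U^a_s=U_se_a$, and let $w$ be the anti-development of $x$. These are semimartingales on the closed interval $[0,1]$, and
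\begin{equation}\label{eq:dev}
dx=U\circ dw,\qquad dU=\II_x(\circ dx,U),\qquad dw=U^\top\circ dx=dB+c_r\,dr .
\end{equation}
Here $B$ is a Brownian motion in $\R^n$, and $\|c_r\|_q\le C_q(1-r)^{-1/2}$ for all $q<\infty$. In the path case $c=0$. In the pinned case $c$ is the logarithmic gradient of the heat kernel, read in the frame $U$. See~\cite{Driver94} and~\cite[Chapter~5]{Hsu}.

Let $\Cyl$ be the algebra of functions $f=F(x_{s_1},\ldots,x_{s_k})$ with $F\in C^\infty(\R^{Nk})$. The gradient $Df\in L^\infty(\mu;H)$ is defined by
\[
D_hf=\langle Df,h\rangle=\sum_i\nabla_iF\cdot U_{s_i}h_{s_i},\qquad h\in H .
\]
Write $\Ric_r$ and $\Rm_r$ for the Ricci and Riemann curvature tensors at $x_r$, read in the frame $U_r$. For Lipschitz $h\in H$ put
\[
\ell_h=\int_0^1\big(\dot h_r+\tfrac12\Ric_rh_r\big)\cdot dw_r,\qquad
\partial_hU_s=\II_{x_s}(U_sh_s,U_s)+U_s\int_0^s\Rm_r(\circ dw_r,h_r).
\]
The second expression is the derivative of parallel transport along the vector field $Uh$. We use Driver's integration by parts formula in the following standard form~\cite{Driver92,Driver94,DR} (see also~\cite{Hsu97} and~\cite[Chapter~8]{Hsu}):
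\begin{equation}\label{eq:ibp}
\E\big[U_s\,D_hf+f\,\partial_hU_s\big]=\E\big[f\,U_s\,\ell_h\big],\qquad f\in\Cyl,\ s\in[0,1].
\end{equation}

With $h^{s,a}=G(s,\cdot)e_a$, define
\begin{equation}\label{eq:beta}
\beta_s=\sum_{a=1}^n\Big((\partial_{h^{s,a}}U_s)e_a-\ell_{h^{s,a}}U^a_s\Big)\in\bigcap_{q<\infty}L^q(\mu;\R^N).
\end{equation}
Since $\langle Df,Dx_s\rangle=\sum_aU^a_sD_{h^{s,a}}f$, formula~\eqref{eq:ibp} gives $\E\langle Df,Dx_s\rangle=-\E[f\beta_s]$. The product rule then shows that the operator~\eqref{eq:L} satisfies
\[
\Ecal(f,g):=\E\langle Df,Dg\rangle=-(f,\Lcal g),\qquad f,g\in\Cyl .
\]
Thus $(\Lcal,\Cyl)$ is symmetric and nonpositive. It obeys the chain rule
\begin{equation}\label{eq:chain}
\Lcal F(f_1,\ldots,f_k)=\sum_i\partial_iF\,\Lcal f_i+\sum_{i,j}\partial^2_{ij}F\,\langle Df_i,Df_j\rangle .
\end{equation}
In particular $\Ecal$ and $D$ are closable. The closure of $\Ecal$ is a Dirichlet form, whose domain is the \emph{strong Sobolev space} $\DD$ and whose semigroup is the \emph{Ornstein--Uhlenbeck semigroup}. Its generator is the Friedrichs extension of $\Lcal$, and so extends the closure $\Lbar$ of $(\Lcal,\Cyl)$.

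All the stochastic integrals we need can be collected in a single equation. Set
\[
K^a_s=\int_0^sU^a_r\wedge\circ dx_r,\qquad J_s=\sum_a\int_0^sU^a_r\wedge\circ dU^a_r .
\]

\begin{lemma}\label{L:Y}
There are vector fields $V_0,\ldots,V_N\in C^\infty_b(\R^m;\R^m)$, a point $y_0\in\R^m$ and a polynomial map $\Pi$ such that the solution of
\begin{equation}\label{eq:Y}
dY_s=\sum_{i=1}^NV_i(Y_s)\circ dx^i_s+V_0(Y_s)\,ds,\qquad Y_0=y_0,
\end{equation}
has $s$, $x$, $U$, $K^a$ and $J$ among its components, and $\beta_s=\Pi(Y_s,Y_1)$.
\end{lemma}

\begin{proof}
We have $G(s,r)=(1-\kappa s)r$ for $r\le s$ and $G(s,r)=s(1-\kappa r)$ for $r\ge s$. Insert this in~\eqref{eq:beta}. It follows that $\beta_s$ is a polynomial in $s$, $U_s$, $\tr\II_{x_s}$, and the values at times $s$ and $1$ of
\[
w,\qquad\int_0^\cdot\Ric_r\,dw_r,\qquad\int_0^\cdot r\,\Ric_r\,dw_r,\qquad\int_0^\cdot r\,\Rm_r(\circ dw_r,e_a).
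\]
Let $Y$ consist of all these processes together with $x$, $K^a$ and $J$. By~\eqref{eq:dev} and the conversion from It\^o to Stratonovich integrals, each has a differential of the form $\sum_i\Phi_i(s,x,U)\circ dx^i+\Phi_0(s,x,U)ds$. The $\Phi_i$ are smooth on the product of $[0,1]$ and the orthonormal frame bundle. This set is compact, so they extend to compactly supported smooth functions on the ambient Euclidean space.
\end{proof}

Let $\Scal$ be the class of processes $v=v_0+\int\phi\,dB+\int\psi\,dr$ with $v_0$ deterministic and
\[
\sup_r\|\phi_r\|_q+\sup_r(1-r)^{1/2}\|\psi_r\|_q<\infty\qquad\text{for all }q<\infty .
\]
It is an algebra, and it contains the components of $Y$. Since $\int_I(1-r)^{-1/2}dr\le2|I|^{1/2}$, the Burkholder--Davis--Gundy inequality gives
\begin{equation}\label{eq:mom}
\|\Delta_Iv\|_q\le C|I|^{1/2},\qquad\Big\|\int_I(v_r-v_s)\circ d\tilde v_r\Big\|_q\le C|I|
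\end{equation}
for $v,\tilde v\in\Scal$ and every interval $I=[s,t]$, dyadic or not.

\section{A larger state space}\label{S:large}

For $\R^N$-valued paths $v,\tilde v$ let
\[
T_I(v,\tilde v)=\int_I(v_r-v_s)\wedge d\tilde v_r-\tfrac12\,\Delta_Iv\wedge\Delta_I\tilde v
\]
be the error of the trapezoid rule. The integral is a Stratonovich or a rough integral, according to context. The L\'evy area of $x$ over $I$ is $A_I=\frac12T_I(x,x)$, and Chen's relation reads
\begin{equation}\label{eq:chen}
A_I=A_{I_-}+A_{I_+}+\tfrac12\,\Delta_{I_-}x\wedge\Delta_{I_+}x .
\end{equation}
A weakly geometric $\alpha$-H\"older rough path is a pair $\bx=(x,A)$, with $A$ antisymmetric and defined on all intervals, such that Chen's relation holds for every subdivision, $|\Delta_Ix|\le C|I|^\alpha$ and $|A_I|\le C|I|^{2\alpha}$. We always take $x_0=0$.

Chen's relation determines the sum $A_{I_-}+A_{I_+}$ and leaves the difference free. This suggests the following coordinates. Given vectors $a_I$ and antisymmetric matrices $A_I$, indexed by the dyadic intervals, let $\Lambda(a,A)$ be the sequence that lists the independent scalar entries of
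\[
a_{[0,1]},\quad A_{[0,1]},\quad\xi_I=|I|^{-\alpha}(a_{I_-}-a_{I_+}),\quad\theta_I=|I|^{-2\alpha}(A_{I_-}-A_{I_+}).
\]
The map $\Lambda$ is linear, and
\begin{equation}\label{eq:Lam}
\|\Lambda(a,A)\|\le C\,[a,A],\qquad\text{where}\quad[a,A]=\big\|(|I|^{-\alpha}a_I)_I\big\|+\big\|(|I|^{-2\alpha}A_I)_I\big\| .
\end{equation}
The same notation and bound apply when the entries lie in $H$.

\begin{lemma}\label{L:coord}
For each $z\in\ell^p$ there is a unique weakly geometric $\alpha$-H\"older rough path $\bx(z)=(x,A)$ with $\Lambda(\Delta x,A)=z$. Its H\"older constants and $[\Delta x,A]$ are at most $C(1+\|z\|)^2$.
\end{lemma}

\begin{proof}
Additivity of increments and~\eqref{eq:chen} force the recursions
\[
a_{I_\pm}=\tfrac12\big(a_I\mp|I|^\alpha\xi_I\big),\qquad
A_{I_\pm}=\tfrac12\big(A_I-\tfrac12a_{I_-}\wedge a_{I_+}\mp|I|^{2\alpha}\theta_I\big).
\]
Let $u_k$ and $e_k$ be the $\ell^p$ norms of $(|I|^{-\alpha}a_I)$ and $(\xi_I)$ over the intervals of length $2^{-k}$. Then $u_{k+1}\le2^{\alpha-1+1/p}(u_k+e_k)$. The factor is less than one, so $\|(u_k)\|\le C\|z\|$. The same argument applies to $A$. The factor is now $2^{2\alpha-1+1/p}<1$, and the forcing term has norm at most $C(\|z\|+\|z\|^2)$. This bounds $[a,A]$.

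In particular $|a_I|+|A_I|^{1/2}\le C(1+\|z\|)|I|^\alpha$ for dyadic $I$. The usual chaining argument, as in Kolmogorov's criterion for rough paths~\cite[Section~3.1]{FH}, extends $(a,A)$ uniquely to all intervals, with a bound of the same form.
\end{proof}

Define $Z=\Lambda(\Delta x,A)$ on $\Omega$, using the Stratonovich areas. By~\eqref{eq:mom}, each entry of $Z$ attached to $I$ has $L^q$ norm at most $C_q|I|^{1/2-\alpha}$. Minkowski's inequality and~\eqref{eq:exp} give
\begin{equation}\label{eq:Zmom}
\E\|Z\|^q<\infty\qquad\text{for all }q<\infty .
\end{equation}
The variable $Z$ determines $x$, and $\bx(Z)$ is almost surely the Stratonovich lift of $x$.

For $z\in\ell^p$ let $Y(z)$ solve~\eqref{eq:Y} as a rough differential equation driven by $\bx(z)$. Read off $x,U,K^a,J$ as components of $Y(z)$, and set $\beta_s=\Pi(Y_s(z),Y_1(z))$. For a continuous semimartingale driver, rough and Stratonovich solutions agree almost surely~\cite[Chapters~14 and~17]{FV}. Hence at $z=Z$ these paths, and their integrals against each other, are the ones from Section~\ref{S:def}. For $h\in H$ put
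\begin{align}
\sigma^1_Ih&=(\Delta_IU)h_s+U_t\,\Delta_Ih,\label{eq:s1}\\
\sigma^2_Ih&=\sum_a\Big(h^a_s\,T_I(U^a,x)+\int_I\dot h^a_r\big(K^a_t-K^a_r-\tfrac12U^a_t\wedge\Delta_Ix\big)dr\Big),\label{eq:s2}\\
b^1_I&=\Delta_I\beta,\label{eq:b1}\\
b^2_I&=T_I(\beta,x)+G(s,t)\sum_aT_I(U^a,U^a)+\int_I\big(G(r,r)-G(s,t)\big)dJ_r .\label{eq:b2}
\end{align}
Finally define $\sigma(z)=\Lambda(\sigma^1,\sigma^2)$ and $b(z)=\Lambda(b^1,b^2)$.

\begin{theorem}\label{T:smooth}
The maps $\sigma:\ell^p\to\ell^p(H)$ and $b:\ell^p\to\ell^p$ are regular. For some $\nu\ge1$ they satisfy $\|\sigma(z)\|+\|b(z)\|\le C(1+\|z\|)^\nu$.
\end{theorem}

For $F\in C^2_b(\ell^p)$ let $F'\sigma\in H$ be the functional $h\mapsto F'\big((\langle\sigma_i,h\rangle)_i\big)$, and set
\begin{equation}\label{eq:A}
\Acal F=\tr F''(\sigma,\sigma)+F'b .
\end{equation}
Let $\Ccal$ be the algebra of random variables $F(Z)$ with $F\in C^2_b(\ell^p)$.

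\begin{theorem}\label{T:domain}
The domain of $\Lbar$ contains $\Ccal$. For $f=F(Z)\in\Ccal$ we have $Df=(F'\sigma)(Z)$ and $\Lbar f=(\Acal F)(Z)$.
\end{theorem}

\section{Uniqueness}\label{S:uniq}

\begin{theorem}\label{T:main}
In both the path case and the pinned case, $(\Lcal,\Cyl)$ is essentially self-adjoint on $L^2(\mu)$.
\end{theorem}

Thus $\Lbar$ is the generator of the Ornstein--Uhlenbeck semigroup. We first draw three consequences.

\begin{corollary}\label{C:MU}
Let $1\le q\le2$. The Ornstein--Uhlenbeck semigroup is the only strongly continuous semigroup on $L^q(\mu)$ whose generator extends $(\Lcal,\Cyl)$. In particular, $(\Lcal,\Cyl)$ is Markov unique.
\end{corollary}

\begin{proof}
The set $(1-\Lcal)\Cyl$ is dense in $L^2(\mu)$, hence in $L^q(\mu)$. So $\Cyl$ is a core for the $L^q$ generator of the Ornstein--Uhlenbeck semigroup. A generator has no proper extension that is again a generator.
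\end{proof}

Let $D^*$ be the adjoint of $D$. The \emph{weak Sobolev space} $W^{1,2}$ consists of those $f\in L^2(\mu)$ for which there is $\Xi\in L^2(\mu;H)$ with
\[
(f,D^*(g\,Dk))=\E[g\langle\Xi,Dk\rangle],\qquad g,k\in\Cyl .
\]
Clearly $\DD\subset W^{1,2}$.

\begin{corollary}\label{C:HW}
If $f\in L^2(\mu)$ satisfies $|(f,\Lcal k)|\le C(\|k\|_2+\|Dk\|_2)$ for all $k\in\Cyl$, then $f\in\DD$. Consequently $W^{1,2}=\DD$.
\end{corollary}

\begin{proof}
The inequality extends to the domain of $\Lbar$. Let $k_j$ be the spectral projection of $f$ for $-\Lbar$ and the interval $[0,j]$. Then $\|Dk_j\|_2^2=-(f,\Lbar k_j)\le C(\|f\|_2+\|Dk_j\|_2)$. Hence $\Ecal(k_j,k_j)$ is bounded and $f\in\DD$. For the last claim, take $g=1$ in the definition of $W^{1,2}$.
\end{proof}

\begin{corollary}\label{C:MP}
Let $X$ be a continuous $\Omega$-valued process whose one-time laws have densities with respect to $\mu$, bounded in $L^2(\mu)$ on bounded time intervals. Suppose that $f(X_t)-\int_0^t\Lcal f(X_r)dr$ is a martingale for every $f\in\Cyl$. Then $X$ is Markov with semigroup $e^{t\Lbar}$. In particular its law is determined by that of $X_0$.
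\end{corollary}

\begin{proof}
Let $\xi$ be a bounded function of $X|_{[0,s]}$. For $t\ge s$ let $g_t\in L^2(\mu)$ be the density of the law of $X_t$ weighted by $\xi$. Then $(g_t,f)=(g_s,f)+\int_s^t(g_r,\Lbar f)dr$ for $f\in\Cyl$, hence for all $f$ in the domain of $\Lbar$. On each bounded spectral subspace this is a linear differential equation with a bounded operator. Therefore $g_t=e^{(t-s)\Lbar}g_s$, which is the Markov property.
\end{proof}

The coefficients $\sigma$ and $b$ are smooth but unbounded. To prove the theorem we truncate them in a way that preserves symmetry, solve the truncated resolvent equation, and remove the truncation by an energy estimate.

\begin{proof}[Proof of Theorem~\ref{T:main}]
Since $\Lcal$ is symmetric and nonpositive, the range of $1-\Lbar$ is closed, and it suffices to show that it is dense. Fix a measurable $g$ with $|g|\le1$.

Choose a smooth $\vartheta:\R\to[0,1]$ that equals one on $(-\infty,1]$ and zero on $[2,\infty)$. Set $\eta_\rho(z)=\vartheta(\|z\|^p/\rho^p)$. As $p$ is even, $\eta_\rho$ is regular, and its first two derivatives are bounded uniformly in $\rho\ge1$. For $\rho\ge2$ put
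\[
\eta=\eta_\rho(Z),\qquad\chi=\eta_{2\rho}(Z),\qquad\zeta=1-\eta_{\rho/2}(Z).
\]
By Theorems~\ref{T:smooth} and~\ref{T:domain}, with $C$ independent of $\rho$,
\begin{equation}\label{eq:cut}
|D\eta|+|\Lbar\eta|\le C\rho^{2\nu}\,{\bf 1}_{\{\rho\le\|Z\|<2\rho\}},\qquad
\zeta+|D\zeta|\le C\rho^{2\nu}\,{\bf 1}_{\{\|Z\|\ge\rho/2\}} .
\end{equation}
Moreover $\zeta=1$ on $\{\|Z\|\ge\rho\}$. On $\{\|Z\|<2\rho\}$, outside of which $\eta$ vanishes, we have $\chi=1$ and $D\chi=0$.

\emph{Step 1: the truncated operator.}
For $f\in\Ccal$ define $\Lcal_\chi f=\chi^2\Lbar f+\langle D\chi^2,Df\rangle$. Then
\begin{equation}\label{eq:Echi}
-(\Lcal_\chi f,k)=\E\big[\chi^2\langle Df,Dk\rangle\big],\qquad f,k\in\Ccal .
\end{equation}
By Theorem~\ref{T:domain}, $\Lcal_\chi$ acts on $F(Z)$ as an operator of the form~\eqref{eq:A} with coefficients
\[
\tilde\sigma=\eta_{2\rho}\,\sigma,\qquad\tilde b_i=\eta_{2\rho}^2\,b_i+\big\langle(\eta_{2\rho}^2)'\sigma,\sigma_i\big\rangle .
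\]
These are regular and vanish outside a ball. By Proposition~\ref{P:gal} there is $\lambda>0$ such that the closure of $(\lambda-\Lcal_\chi)\Ccal$ in $L^2(\mu)$ contains all $\psi(Z_1,\ldots,Z_k)$ with $\psi\in C_b^\infty(\R^k)$. Such functions are dense because $Z$ determines $x$. Hence $(\Lcal_\chi,\Ccal)$ is essentially self-adjoint.

Its closure is therefore the generator of the closure of the form~\eqref{eq:Echi}. This is a Dirichlet form, since $\Ccal$ is stable under composition with smooth functions~\cite[Theorem~3.1.1]{FOT}. Thus $u=(1-\overline{\Lcal_\chi})^{-1}g$ satisfies $|u|\le1$. Choose $f_j\in\Ccal$ with $f_j\to u$ and $(1-\Lcal_\chi)f_j\to g$ in $L^2(\mu)$. By~\eqref{eq:Echi}, $\chi Df_j$ converges to some $\Xi$ in $L^2(\mu;H)$.

\emph{Step 2: an energy estimate.}
Pair $(1-\Lcal_\chi)f_j$ with $\zeta^2f_j$, use~\eqref{eq:Echi}, and let $j\to\infty$. Since $D\zeta$ is bounded, we get
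\[
\E\big[\zeta^2(u^2+|\Xi|^2)\big]=\E[\zeta^2gu]-2\,\E\big[\zeta u\langle\Xi,\chi D\zeta\rangle\big]
\le\E[\zeta^2]+\tfrac12\E\big[\zeta^2|\Xi|^2\big]+2\,\E|D\zeta|^2 .
\]
Together with~\eqref{eq:cut} this yields
\begin{equation}\label{eq:energy}
\E\big[|\Xi|^2;\ \|Z\|\ge\rho\big]\le C\rho^{4\nu}\mu(\|Z\|\ge\rho/2).
\end{equation}

\emph{Step 3: removing the truncation.}
The function $\eta f_j$ lies in $\Ccal$, and
\[
(1-\Lbar)(\eta f_j)=\eta\,(1-\Lcal_\chi)f_j-f_j\Lbar\eta-2\langle D\eta,\chi Df_j\rangle .
\]
Letting $j\to\infty$, we find that $g_\rho=\eta g-u\Lbar\eta-2\langle D\eta,\Xi\rangle$ lies in the range of $1-\Lbar$. By~\eqref{eq:cut} and~\eqref{eq:energy},
\[
\|g-g_\rho\|_2^2\le C\rho^{8\nu}\mu(\|Z\|\ge\rho/2).
\]
The right side tends to zero as $\rho\to\infty$, by~\eqref{eq:Zmom}. So the range contains every bounded function, and the theorem follows.
\end{proof}

\section{The coefficients are smooth}\label{S:smooth}

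This section proves Theorem~\ref{T:smooth}. We use two standard facts from rough path theory; see \cite[Chapters~10 and~11]{FV} and~\cite[Chapters~4, 7 and~8]{FH}. Let $\bx=(x,A)$ be a weakly geometric $\alpha$-H\"older rough path. Recall that a path $v$ is \emph{controlled} by $\bx$ if $v_t-v_s=v'_s(x_t-x_s)+O(|t-s|^{2\alpha})$ for some $v'\in C^\alpha$.

\begin{itemize}
\item[(a)] The solution of an equation driven by $\bx$, with $C^\infty_b$ vector fields and drift, is smooth in the initial value. Its derivatives solve the formally differentiated equations. For initial values in a bounded set, every smooth function of the solution and finitely many of these derivatives is a controlled path, with norm bounded in terms of the H\"older constants of $\bx$. For polynomials in the solution itself, the bound is polynomial in these constants.

\item[(b)] Controlled paths $v,\tilde v$ satisfy
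\begin{gather*}
|\Delta_Iv|\le C\big(|\Delta_Ix|+|I|^{2\alpha}\big),\\
\Big|\int_I(v_r-v_s)\,d\tilde v_r\Big|\le C\big(|\Delta_Ix|^2+|A_I|+|I|^{3\alpha}\big),
\end{gather*}
where $C$ is a polynomial in the norms of $v$, $\tilde v$ and $\bx$.
\end{itemize}

In~(b) the leading terms involve only the increment and area of the driver over the \emph{same} interval, and the remainders have room to spare. This is why no regularity is lost below.

\begin{lemma}\label{L:reg}
Let $F_1,F_2$ be polynomials on $\R^m$ and write $Y=Y(z)$. The maps
\begin{gather*}
z\mapsto F_1(Y)\in C^\alpha[0,1],\qquad z\mapsto\big(|I|^{-\alpha}\Delta_IF_1(Y)\big)_I\in\ell^p,\\
z\mapsto\Big(|I|^{-2\alpha}\int_I\big(F_1(Y_r)-F_1(Y_s)\big)\,dF_2(Y_r)\Big)_I\in\ell^p
\end{gather*}
are regular and have polynomial growth.
\end{lemma}

\begin{proof}
We have $(|I|^\alpha)_I\in\ell^p$, and the entrywise product is a bounded bilinear operation on $\ell^p$. So (a), (b) and Lemma~\ref{L:coord} show that the three maps take values in the stated spaces and have polynomial growth.

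To differentiate them, we realize a family of drivers as linear images of a single rough path. Fix $z,z^1,\ldots,z^k\in\ell^p$ with $\|z\|\le\rho$ and $\|z^j\|\le1$. Denote their vector entries by $\xi,\xi^j$ and their matrix entries by $\theta,\theta^j$, including the entries attached to $[0,1]$. Define coordinates $\hat z$ of a rough path in $\R^{N(k+1)}$ by
\[
\hat\xi=\begin{pmatrix}\xi\\ \xi^1\\ \vdots\\ \xi^k\end{pmatrix},\qquad
\hat\theta=\begin{pmatrix}\theta&\theta^1/2&\cdots&\theta^k/2\\ \theta^1/2&0&\cdots&0\\ \vdots&\vdots&&\vdots\\ \theta^k/2&0&\cdots&0\end{pmatrix}.
\]
The matrices $\hat\theta$ are antisymmetric because $\theta$ and $\theta^j$ are. Let $\hat\bx=(\hat x,\hat A)$ be the rough path that Lemma~\ref{L:coord} assigns to $\hat z$. Its H\"older constants and $[\Delta\hat x,\hat A]$ are bounded in terms of $\rho$ and $k$.

For $\varepsilon\in\R^k$ let $\pi_\varepsilon=(\Id,\varepsilon_1\Id,\ldots,\varepsilon_k\Id):\R^{N(k+1)}\to\R^N$. Then
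\[
\pi_\varepsilon\hat\xi=\xi+\sum_j\varepsilon_j\xi^j,\qquad\pi_\varepsilon\hat\theta\pi_\varepsilon^\top=\theta+\sum_j\varepsilon_j\theta^j .
\]
By the uniqueness in Lemma~\ref{L:coord}, $\bx(z+\sum_j\varepsilon_jz^j)$ is the image of $\hat\bx$ under $\pi_\varepsilon$. Hence $Y^\varepsilon=Y(z+\sum_j\varepsilon_jz^j)$ solves
\[
dY^\varepsilon=V(Y^\varepsilon)\,\pi_\varepsilon\,d\hat\bx+V_0(Y^\varepsilon)\,ds,\qquad V=(V_1,\ldots,V_N),
\]
and here the driver does not depend on $\varepsilon$.

Regard $\varepsilon$ as an additional, constant component of the solution, and cut off the vector fields for large $\varepsilon$. By~(a), $Y^\varepsilon$ is smooth in $\varepsilon$. Every partial derivative of $F_1(Y^\varepsilon)$ or $F_2(Y^\varepsilon)$ of order at most $k$, taken at $\varepsilon=0$, is controlled by $\hat\bx$ with norm at most $C(\rho,k)$. The integral $\int F_1(Y^\varepsilon)dF_2(Y^\varepsilon)$ is a component of an enlarged equation of the same kind, so it is smooth in $\varepsilon$ and can be differentiated by Leibniz' rule. Thus $\partial_{\varepsilon_1}\cdots\partial_{\varepsilon_k}$ of the integral in the lemma is a sum of $2^k$ integrals $\int_I(v_r-v_s)d\tilde v_r$, with $v,\tilde v$ such controlled paths. Apply~(b) with $\hat\bx$ in place of $\bx$. For each of the three maps, the derivative $\partial_{\varepsilon_1}\cdots\partial_{\varepsilon_k}$ at $\varepsilon=0$, computed entry by entry, has norm at most $C(\rho,k)$ in the target space.

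We have shown that each scalar entry is smooth on finite-dimensional subspaces of $\ell^p$, and that the entrywise differentials of every order are bounded multilinear maps, uniformly on bounded sets. For $C^\alpha$, the entries are the values and H\"older quotients of the path. Taylor's formula with integral remainder, applied entry by entry, now shows that these differentials are Fr\'echet derivatives.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:smooth}]
By~\eqref{eq:Lam} it suffices to treat each term in \eqref{eq:s1}--\eqref{eq:b2}, with weight $|I|^{-\alpha}$ in \eqref{eq:s1} and \eqref{eq:b1}, and weight $|I|^{-2\alpha}$ in \eqref{eq:s2} and \eqref{eq:b2}. We check that each is a bounded multilinear expression in the maps of Lemma~\ref{L:reg}.

The functionals $h\mapsto h^a_s$ have norm at most one on $H$. Also, $\beta_s$ is a finite sum of terms $F(Y_1)\tilde F(Y_s)$ with $F$ and $\tilde F$ polynomial. This takes care of the terms involving $\Delta_IU$, $\Delta_I\beta$ and $T_I$. Three terms remain.

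As a functional of $h$, the term $U_t\Delta_Ih$ has norm at most $C|I|^{1/2}\|U\|_{C^\alpha}$. The integral in~\eqref{eq:s2} has norm at most
\[
C|I|^{1/2+\alpha}\big(\|K^a\|_{C^\alpha}+\|U\|_{C^\alpha}\|x\|_{C^\alpha}\big).
\]
Finally, the function $r\mapsto G(r,r)-G(s,t)$ is $O(|I|)$ on $I$ and has bounded derivative. Integrating by parts, the integral in~\eqref{eq:b2} is at most $C|I|^{1+\alpha}\|J\|_{C^\alpha}$. After weighting, the powers of $|I|$ in these three bounds are $1/2-\alpha$, $1/2-\alpha$ and $1-\alpha$. All give sequences in $\ell^p$ by~\eqref{eq:exp}.
\end{proof}

\section{L\'evy areas lie in the domain}\label{S:domain}

This section proves Theorem~\ref{T:domain}. The increments are cylinder functions, and by definition
\begin{equation}\label{eq:lev1}
D\Delta_Ix=\sigma^1_I(Z),\qquad\Lcal\Delta_Ix=b^1_I(Z).
\end{equation}
For the areas, let $\pi=\{s=r_0<\cdots<r_l=t\}$ be a partition of $I$ with mesh $|\pi|$, and define
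\[
T^\pi(v,\tilde v)=\sum_k\tfrac12(v_{r_k}+v_{r_{k+1}})\wedge(\tilde v_{r_{k+1}}-\tilde v_{r_k})-\tfrac12(v_s+v_t)\wedge\Delta_I\tilde v .
\]
Expanding and telescoping gives
\[
T^\pi(v,\tilde v)=\tfrac12\sum_k\big(v_{r_k}\wedge\tilde v_{r_{k+1}}+\tilde v_{r_k}\wedge v_{r_{k+1}}\big)-\tfrac12\big(v_s\wedge\tilde v_t+\tilde v_s\wedge v_t\big).
\]
So $T^\pi$ is symmetric. The entries of $A^\pi=\frac12T^\pi(x,x)$ are cylinder functions.

\begin{lemma}\label{L:area}
As $|\pi|\to0$ we have $A^\pi\to A_I$, $DA^\pi\to\sigma^2_I(Z)$ and $\Lcal A^\pi\to b^2_I(Z)$, in $L^q(\mu)$ for every $q<\infty$.
\end{lemma}

\begin{proof}
Let $v,\tilde v\in\Scal$. By~\eqref{eq:mom} and the Burkholder--Davis--Gundy inequality, left-point Riemann sums approximate the It\^o integral $\int v\,d\tilde v$ in $L^q$ with error $O(|\pi|^{1/2})$, uniformly over subintervals. By the product formula, the sums of products of increments approximate the covariation at the same rate. Hence trapezoid sums approximate the Stratonovich integral, and
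\begin{equation}\label{eq:trap}
T^\pi(v,\tilde v)\to T_I(v,\tilde v)\quad\text{in }L^q(\mu)
\end{equation}
when the components of $v$ and $\tilde v$ lie in $\Scal$. In particular $A^\pi\to A_I$.

\emph{The gradient.} By symmetry, $D_hA^\pi=T^\pi(Uh,x)$. Writing $h_{r_k}=h_s+\int_s^{r_k}\dot h_rdr$, we get
\[
D_hA^\pi=\sum_a\Big(h^a_s\,T^\pi(U^a,x)+\int_I\dot h^a_r\,T^\pi({\bf 1}_{(r,t]}U^a,x)\,dr\Big).
\]
For $s<r<t$, the quantity $T^\pi({\bf 1}_{(r,t]}U^a,x)$ has three parts: a trapezoid sum over the intervals to the right of $r$, one term of size $O(|\pi|^{1/2})$ in $L^q$, and $-\frac12U^a_t\wedge\Delta_Ix$. It therefore converges in $L^q$ to $K^a_t-K^a_r-\frac12U^a_t\wedge\Delta_Ix$, uniformly in $r$. By Minkowski's inequality, $DA^\pi\to\sigma^2_I(Z)$ in $L^q(\mu;H)$.

\emph{The generator.} From~\eqref{eq:L},
\[
\Lcal(x_r\wedge x_{r'})=\beta_r\wedge x_{r'}+x_r\wedge\beta_{r'}+2G(r,r')\sum_aU^a_r\wedge U^a_{r'} .
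\]
Consequently
\[
\Lcal A^\pi=T^\pi(\beta,x)+\sum_{a,k}G(r_k,r_{k+1})\,U^a_{r_k}\wedge(U^a_{r_{k+1}}-U^a_{r_k})-G(s,t)\sum_aU^a_s\wedge U^a_t .
\]
The process $\beta$ is not adapted. However, by Lemma~\ref{L:Y} it is a finite sum of terms $F(Y_1)v$ with $v\in\Scal$, and $F(Y_1)$ has moments of all orders. So \eqref{eq:trap} and H\"older's inequality give $T^\pi(\beta,x)\to T_I(\beta,x)$.

The double sum is the It\^o integral of a step process. It converges in $L^q$ to $\sum_a\int_IG(r,r)U^a_r\wedge dU^a_r$. This equals $\int_IG(r,r)dJ_r$, because the Stratonovich correction is the antisymmetric part of a symmetric matrix. Since
\[
\sum_aT_I(U^a,U^a)=\Delta_IJ-\sum_aU^a_s\wedge U^a_t,
\]
the limit of $\Lcal A^\pi$ is~\eqref{eq:b2}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:domain}]
Each $Z_i$ is a finite linear combination of entries of increments or areas. By~\eqref{eq:lev1} and Lemma~\ref{L:area} there are $f^k_i\in\Cyl$ with
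\[
f^k_i\to Z_i,\qquad Df^k_i\to\sigma_i(Z),\qquad\Lcal f^k_i\to b_i(Z)\qquad\text{in }L^4(\mu)\text{ as }k\to\infty .
\]
Let $F\in C^\infty_b(\R^j)$. By~\eqref{eq:chain}, $F(f^k_1,\ldots,f^k_j)$, its gradient and its image under $\Lcal$ converge in $L^2(\mu)$ to $F(Z)$, $(F'\sigma)(Z)$ and $(\Acal F)(Z)$. This proves the theorem for such $F$, and by mollification for $F\in C^2_b(\R^j)$.

For general $F\in C^2_b(\ell^p)$, apply this to $F_j=F\circ P_j$. Then $F_j\to F$, $F_j'\sigma\to F'\sigma$ and $\Acal F_j\to\Acal F$ pointwise on $\ell^p$. By~\eqref{eq:tr} all these functions are dominated by $C(1+\|\sigma\|^2+\|b\|)$. Evaluated at $Z$, this bound lies in $L^2(\mu)$ by Theorem~\ref{T:smooth} and~\eqref{eq:Zmom}. Since $D$ and $\Lbar$ are closed, the result follows.
\end{proof}

\section{Weights of Bessel type}\label{S:Bessel}

Corollary~\ref{C:HW} is a regularity statement for very weak solutions. It can take the place of mollification when the measure carries a singular weight. Let $\varphi\in\DD$ be bounded and nonnegative, let $m=\varphi^2\mu$, and define
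\[
\Lcal^\varphi f=\Lcal f+2\varphi^{-1}\langle D\varphi,Df\rangle\quad\text{on }\{\varphi>0\},\qquad f\in\Cyl .
\]
Then $\Lcal^\varphi f\in L^2(m)$ and $\int k\,\Lcal^\varphi f\,dm=-\int\langle Dk,Df\rangle\,dm$ for $f,k\in\Cyl$.

\begin{theorem}\label{T:weight}
The set $(1-\Lcal^\varphi)\Cyl$ is dense in $L^1(m)$, and $(\Lcal^\varphi,\Cyl)$ is Markov unique on $L^2(m)$.
\end{theorem}

\begin{proof}
Suppose $|g|\le1$ and $\int g\,(1-\Lcal^\varphi)f\,dm=0$ for all $f\in\Cyl$. With $v=g\varphi^2$ this reads
\[
(v,(1-\Lcal)f)=2\,\E\big[g\varphi\langle D\varphi,Df\rangle\big].
\]
Corollary~\ref{C:HW} gives $v\in\DD$. Hence
\begin{equation}\label{eq:weak}
(v,f)+\E\langle Dv-2g\varphi D\varphi,Df\rangle=0\qquad\text{for all }f\in\DD .
\end{equation}

The function $g_j=v\max(\varphi,1/j)^{-2}$ is bounded and lies in $\DD$. On $\{\varphi>1/j\}$ we have $g_j=g$ and $\varphi^2Dg_j=Dv-2g\varphi D\varphi$. Let $\eta_j=1-\vartheta(j\varphi)$, with $\vartheta$ as in Section~\ref{S:uniq}, and take $f=\eta_j^2g_j$ in~\eqref{eq:weak}. This gives
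\[
\int\eta_j^2\big(g^2+|Dg_j|^2\big)dm=-2\int\eta_j\,g\,\langle Dg_j,D\eta_j\rangle\,dm .
\]
Therefore
\[
\int\eta_j^2g^2\,dm\le\int|D\eta_j|^2dm\le C\,\E\big[|D\varphi|^2;\ 0<\varphi\le2/j\big]\to0 .
\]
So $g=0$ $m$-a.e., which proves density.

Now consider a symmetric sub-Markovian semigroup on $L^2(m)$ whose generator extends $\Lcal^\varphi$. Its resolvent at $1$ is a contraction in $L^1(m)$ and maps $(1-\Lcal^\varphi)f$ to $f$. By density this determines the resolvent, and hence the semigroup.
\end{proof}

The following is a counterpart over path and loop space of the uniqueness theorem in~\cite{Larsson}.

\begin{corollary}\label{C:Bessel}
Let $\Psi$ be a square matrix of cylinder functions and let $\delta>2$. On the set $\{\det\Psi>0\}$, with the measure $(\det\Psi)^{\delta-1}\mu$, the operator
\[
f\mapsto\Lcal f+(\delta-1)\sum_{i,j}(\Psi^{-1})_{ji}\,\langle D\Psi_{ij},Df\rangle,\qquad f\in\Cyl,
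\]
is Markov unique.
\end{corollary}

\begin{proof}
Let $P=\det\Psi\in\Cyl$. The operator is $\Lcal^\varphi$ for $\varphi=P_+^{(\delta-1)/2}$, so we only need to check that $\varphi\in\DD$. For $0<\varepsilon<1$,
\[
(\delta-2)\,\E\big[(P+\varepsilon)^{\delta-3}|DP|^2;\ P>0\big]=-\big((P_++\varepsilon)^{\delta-2},\Lcal P\big)\le C .
\]
Thus the functions $(P_++\varepsilon)^{(\delta-1)/2}$ are bounded in $\DD$. They converge uniformly to $\varphi$ as $\varepsilon\downarrow0$.
\end{proof}

\begin{remark}
We do not treat $0<\delta\le2$, where in general a boundary condition enters for $\delta<2$. Nor do we address noncompact manifolds or $L^q$ uniqueness for $q>2$.
\end{remark}

\appendix

\section{Finite-dimensional approximation in $\ell^p$}\label{A:gal}

\begin{proposition}\label{P:gal}
Let $\sigma:\ell^p\to\ell^p(H)$ and $b:\ell^p\to\ell^p$ be any regular maps that vanish outside a ball, and define $\Acal$ by~\eqref{eq:A}. There is $\lambda>0$ with the following property. For every $k$ and $\psi\in C^\infty_b(\R^k)$ there are $F_j\in C^2_b(\ell^p)$ such that $(\lambda-\Acal)F_j\to\psi\circ P_k$ pointwise and boundedly.
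\end{proposition}

\begin{proof}
Identify $\R^j$ with $P_j\ell^p$, equipped with the $\ell^p$ norm. Let $W$ be a cylindrical Brownian motion on $H$, and write $E$ for expectation with respect to it. For $j\ge k$ consider the equation
\[
dX=\sqrt2\,P_j\sigma(X)\,dW+P_jb(X)\,dt,\qquad X_0=z\in\R^j,
\]
with generator $\Acal_j$. Its coefficients are smooth with bounded derivatives. Hence $X$ is differentiable in $z$ to all orders in every $L^q$, and $E\psi(X_t)$ is a classical solution of the backward equation. All constants below are independent of $j$.

For $q\ge p$, the function $v\mapsto\|v\|^q$ is $C^2$. By H\"older's inequality its first and second derivatives have norms at most $C\|v\|^{q-1}$ and $C\|v\|^{q-2}$. If $dv=\sqrt2\,a\,dW+c\,dt$, then It\^o's formula and~\eqref{eq:tr} give
\begin{equation}\label{eq:ito}
\frac{d}{dt}E\|v\|^q\le C\,E\big[\|v\|^{q-2}\|a\|^2+\|v\|^{q-1}\|c\|\big].
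\end{equation}

Let $v$ and $\tilde v$ be the first and second derivatives of $X$ with respect to $z$, in the direction of a unit vector. In the equation for $v$ we have $\|a\|+\|c\|\le C\|v\|$. In the equation for $\tilde v$ we have $\|a\|+\|c\|\le C(\|\tilde v\|+\|v\|^2)$. Apply~\eqref{eq:ito} to $v$ with $q=2p$, and to $\tilde v$ with $q=p$. The inequalities of Young and Gronwall yield
\[
E\|v_t\|^{2p}+E\|\tilde v_t\|^p\le Ce^{C_0t}.
\]
By the chain rule and polarization, the first two derivatives of $z\mapsto E\psi(X_t)$ have norms at most $C_\psi e^{C_0t}$.

Take $\lambda=C_0+1$ and $u_j(z)=\int_0^\infty e^{-\lambda t}E\psi(X_t)\,dt$. Then $u_j\in C^2_b(\R^j)$ and $(\lambda-\Acal_j)u_j=\psi$, and $\|u_j'\|+\|u_j''\|\le C_\psi$ uniformly in $j$. Set $F_j=u_j\circ P_j$. The expressions $\Acal F_j(z)$ and $(\Acal_ju_j)(P_jz)$ differ only in that the coefficients are evaluated at $z$ in the first and at $P_jz$ in the second. So, by~\eqref{eq:tr},
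\[
|(\lambda-\Acal)F_j(z)-\psi(P_kz)|\le C_\psi\big(\|\sigma(z)-\sigma(P_jz)\|+\|b(z)-b(P_jz)\|\big).
\]
The right side is bounded, and it tends to zero because $P_jz\to z$ in $\ell^p$.
\end{proof}

\end{document}
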